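# Plurisubharmonicity on Berkovich spaces can be tested on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gubler and Rabinoff call a function on a Berkovich space *classically psh* if it is upper semicontinuous and subharmonic along all analytic curves. They prove maximum principles for such functions. We show that on every affinoid space, over every non-archimedean field, these are exactly the decreasing limits of finite maxima of functions $\lambda\log|f|+c$. Hence the maximum principle holds for all holomorphic hulls, and semipositivity of metrics on ample line bundles can be tested on curves. We deduce continuity of psh envelopes on normal projective varieties over every non-archimedean field. We also prove that pluriharmonic functions are piecewise linear, which answers a question of Gubler and Rabinoff.

## 1. Introduction

Let $k$ be a complete non-archimedean field of any characteristic, possibly trivially valued. We identify schemes of finite type with their Berkovich analytifications.

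Following [GR], an upper semicontinuous (usc) function $u\colon X\to[-\infty,\infty)$ is *classically psh* if its pullback along every morphism $C\to X_K$ is subharmonic in Thuillier's sense or identically $-\infty$. Here $K$ is any nontrivially valued complete extension of $k$, and $C$ is any connected smooth strictly $K$-analytic curve. Metrics on line bundles are written additively. A metric is classically psh if its local potentials are.

A *Fubini–Study (FS) function* on an affinoid space $X$ is a real-valued function
$$\max_{1\le i\le l}(\lambda_i\log|f_i|+c_i),\qquad f_i\in\mathcal O(X),\ \lambda_i\in\mathbb Q_{>0},\ c_i\in\mathbb R .$$
An *FS metric* on an ample line bundle $L$ is a metric $\max_i(\frac1m\log|s_i|+c_i)$, where the $s_i$ are finitely many sections of $mL$ without common zero. The *envelope* of a continuous function or metric $\phi$ is
$$P\phi=\sup\{\psi:\ \psi\text{ is FS and }\psi\le\phi\}.$$
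It is lower semicontinuous (lsc).

### Previous results

Gubler and Rabinoff prove that classically psh functions satisfy the local maximum principle, and that on an affinoid they attain their maximum on the Shilov boundary [GR, Theorems 6.1, 6.4]. They deduce that the pluriharmonic functions on a quasicompact space form a finite-dimensional space. They show that these functions are piecewise linear when there is a strictly semistable model, and leave the general case open.

Decreasing limits of FS functions are classically psh. In the converse direction, Thuillier [Th] has regularization results on smooth curves, and [GR, Theorem 4.3] shows that a piecewise linear classically psh function is semipositive. To my knowledge, the converse was open even for continuous functions on the bidisc.

Wu [Wu] proves two comparison theorems for projective varieties over discretely or trivially valued fields.

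- In equicharacteristic zero, if $k$ has a countable dense subfield, a metric on an ample bundle is psh in the global sense of [BFJ, BJ] as soon as its pullback to a modification is.
- If the envelope property holds, locally approximable metrics are globally psh.

Both theorems assume that approximations already exist, on a modification or locally.

Continuity of $P\phi$ is conjectured on normal projective varieties over every non-archimedean field (see [BE], [BGM, §1.5]). After the smooth cases in [BFJ, BJ, GJKM, FGK], Wu proved it over discretely or trivially valued fields of equicharacteristic zero. Fang, Han and Xia [FHX] proved the envelope property for unibranch varieties over algebraically closed trivially valued fields, for all real numerical classes.

### New results

**Theorem A.** *Let $X$ be any $k$-affinoid space. A function $u\colon X\to[-\infty,\infty)$ is classically psh if and only if it is the pointwise limit of a decreasing net of FS functions on $X$. For convergence on a given compact subset of $\operatorname{Int}(X)$, a decreasing sequence suffices.*

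**Corollary (maximum principle for hulls).** *Let $S\subset X$ be compact and nonempty, and put*
$$\widehat S=\{x\in X:\ |f(x)|\le\max_S|f|\ \text{ for all }f\in\mathcal O(X)\}.$$
*Then $\max_{\widehat S}u=\max_Su$ for every classically psh function $u$.*

Indeed, the equality is clear for FS functions and passes to decreasing limits by compactness. The global maximum principle of [GR] is the case where $S$ is the Shilov boundary.

Nets cannot be avoided at the boundary. The indicator function of the Gauss point of the closed unit disc is classically psh [GR, Proposition 3.5(3)]. If the residue field is uncountable, it is not an infimum of countably many continuous functions.

**Theorem B.** *Let $L$ be an ample line bundle on a projective $k$-scheme $X$. For a possibly singular metric $u$ on $L$, the following are equivalent.*

1. *$u$ is classically psh.*
2. *$p^*u$ is classically psh for some proper surjective morphism of schemes $p\colon Y\to X$.*
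3. *$u$ is the limit of a decreasing sequence of FS metrics.*

For ample bundles, this extends both comparison theorems of Wu to all fields, with no envelope hypothesis. It also shows that a continuous metric is semipositive in Zhang's sense if and only if it is subharmonic along curves.

**Theorem C.** *Let $X$ be a geometrically unibranch (for example, normal) projective $k$-variety and let $L$ be ample. Then $P\phi$ is continuous for every continuous metric $\phi$ on $L$.*

This includes $k=\mathbb Q_p$, $\mathbb C_p$ and $\mathbb F_q((t))$, in every dimension. We treat only ample line bundles.

A real function $h$ is *pluriharmonic* if $\pm h$ are classically psh. It is *$\mathbb R$-PL* if it is a real linear combination of functions $\log|f|$ with $f$ invertible, locally for the G-topology of strictly analytic domains.

**Theorem D.** *If $k$ is nontrivially valued, every pluriharmonic function on a strictly $k$-analytic space is $\mathbb R$-PL.*

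### Method and credits

The main step is on $\mathbb P^N$. A Crofton formula turns subharmonicity on curves into a Monge–Ampère comparison principle. After a field extension every point becomes rational, and the comparison principle then gives a uniform estimate.

Several auxiliary ideas come from elsewhere. The iteration in Proposition 3.2 is modelled on Dinew's partial comparison principle [Di]. Regularization by a group action and the graph construction of Oka are classical in complex analysis. The use of traces together with Rossi's principle [Ro] in §5 goes back to Fornæss and Narasimhan [FN], and Wu brought it to Berkovich spaces. The passage from smooth to normal varieties in §7 follows [Wu, FHX].

## 2. Preliminaries

We use the following results of [GR].

**(G1)** [GR, Proposition 4.2] Classically psh functions form a sheaf containing the constants and all $\log|f|$. They are stable under sums, positive multiples, finite maxima, decreasing nets, pullbacks and ground field extension. If $q$ is finite and surjective and $u\circ q$ is classically psh, then so is $u$.

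**(G2)** [GR, Theorems 6.1, 6.4] A classically psh function is constant near any interior point at which it has a local maximum. On an affinoid, it attains its maximum on the Shilov boundary.

By *Dini's lemma* we mean the following fact and its dual. If a decreasing net of usc functions on a compact space has infimum everywhere strictly below an lsc function, then some member is everywhere strictly below that function.

Let $X$ be affinoid, or projective with an ample line bundle. A usc function or metric $u$ is the infimum of the decreasing net of continuous $\phi>u$. By Dini's lemma, the following are therefore equivalent:

- $u$ is the limit of a decreasing net of FS functions or metrics;
- for every continuous $\phi>u$ there is an FS $\psi$ with $u<\psi<\phi$;
- $u\le P\phi$ for every continuous $\phi\ge u$.

We then call $u$ *approximable*. Approximability is preserved by decreasing limits and by pullback along morphisms of affinoids. By (G1), approximable implies classically psh.

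By the ultrametric inequality, an FS function does not change when the $f_i$ are perturbed slightly. The same holds for FS metrics.

We often assume:

$(*)$ *$k$ is algebraically closed and nontrivially valued.*

Under $(*)$, every FS function or metric is a uniform limit of *pure* ones, meaning those of the form $\frac1m\log\max_i|f_i|$.

**Lemma 2.1.** *Let $X$ be as above. There is an extension $K/k$ satisfying $(*)$, with $X_K$ strictly analytic, that has the following property. If $\pi\colon X_K\to X$ is the projection and $\psi$ is FS on $X_K$, then the fibrewise maximum $\pi_*\psi$ is FS on $X$. In particular, $u$ is approximable if $\pi^*u$ is.*

*Proof.* Take for $K$ the completed algebraic closure of a suitable field $k_r$ as in [GR, §2.11]. We treat the two extensions separately.

For $k_r/k$, we may perturb each function occurring in $\psi$ to a Laurent polynomial $f=\sum f_\nu T^\nu$ with coefficients on $X$. The maximum of $|f|$ on the fibre over $x$ is $\max_\nu|f_\nu(x)|r^\nu$.

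For the completed algebraic closure, we may assume that $f$ is defined over a finite extension. Let $T^d+a_1T^{d-1}+\dots+a_d$ be its characteristic polynomial over $X$. The fibrewise maximum of $|f|$ is $\max_i|a_i|^{1/i}$.

Both formulas apply equally to sections. Finally, $\pi^*u<\psi<\pi^*\phi$ implies $u<\pi_*\psi<\phi$. ∎

**Lemma 2.2 (cut-off).** *Let $\gamma=\max_i|g_i|$ for finitely many analytic functions $g_i$ on a space $Y$. Let $0<\rho<\rho_1<\rho_0$ and $C>0$. There is an integer $A>0$ with the following property. If $w\le C$ is classically psh on $\{\gamma<\rho_0\}$, then*
$$\max\{w,\,-C,\,A\log(\gamma/\rho_1)\},$$
*extended by $A\log(\gamma/\rho_1)$, is classically psh on $Y$. It equals $\max\{w,-C\}$ on $\{\gamma\le\rho\}$.*

*Proof.* Fix $\rho_2\in(\rho_1,\rho_0)$. Choose $A$ with $A\log(\rho/\rho_1)\le-C$ and $A\log(\rho_2/\rho_1)\ge C$. Apply the sheaf property to the cover by $\{\gamma<\rho_0\}$ and $\{\gamma>\rho_2\}$. ∎

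We also need to extend functions from $\mathbb A^N$ to $\mathbb P^N$. Let $\psi=\max_i(\lambda_i\log|f_i|+c_i)$ with polynomials $f_i$, and let $D\ge\max_i\lambda_i\deg f_i$ be a positive integer. Homogenizing shows that, for all real $c,c'$,
$$\psi_0=\max\{\psi,\ c',\ D\log|z_1|-c,\ \dots,\ D\log|z_N|-c\}\tag{2.1}$$
is $D$ times the potential of an FS metric on $\mathcal O_{\mathbb P^N}(1)$. Hence a classically psh function on $\mathbb A^N$ that equals $\psi_0$ outside a compact set is $D$ times the potential of a classically psh metric.

## 3. Projective space

In this section $(*)$ holds, $N\ge1$, and all metrics are on $\mathcal O_{\mathbb P^N}(1)$. All FS metrics are taken pure, which does not affect envelopes. Put $\phi_0=\log\max_i|z_i|$. By Stone–Weierstrass, differences of FS metrics span a dense subspace of $C^0(\mathbb P^N)$.

We use the following known results. For (M1) and (M3), see [BGM, §1.6].

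**(M1)** FS metrics $\psi_1,\dots,\psi_d$ and an effective $d$-dimensional $\mathbb Q$-cycle $V$ define a positive, finitely supported measure $dd^c\psi_1\wedge\dots\wedge dd^c\psi_d\wedge[V]$. It is symmetric in the metrics, satisfies the projection formula, and is compatible with field extension. For $V$ integral, it is supported at the points reducing to generic points of the special fibre, in any model with reduced special fibre on which the metrics are determined. Such models are cofinal. The operator $\operatorname{MA}(\psi)=(dd^c\psi)^N$ extends weakly continuously to uniform limits. The measure $\operatorname{MA}(\phi_0)$ is the Dirac mass at the Gauss point.

**(M2)** (Poincaré–Lelong; [GH, §1.4], [BE, §8].) Let $V$ be integral of dimension $d$ and let $\sigma\ne0$ be a section of $\mathcal O_V(m)$. Let $\psi$ be FS, let $g$ be a difference of FS metrics, and let $T$ be a product of $d-1$ curvatures of FS metrics. Then
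$$\int g\,T\wedge\tfrac1m[\operatorname{div}\sigma]-\int g\,T\wedge dd^c\psi\wedge[V]=\int\bigl(\tfrac1m\log|\sigma|-\psi\bigr)\,dd^cg\wedge T\wedge[V].$$

**(M3)** There is an energy functional $E$ on FS metrics with
$$E(\psi')-E(\psi)=\frac1{N+1}\sum_{j=0}^N\int(\psi'-\psi)\,(dd^c\psi')^j\wedge(dd^c\psi)^{N-j}.$$

**(M4)** [BGM, Theorem B] If $P\phi$ is continuous for every continuous $\phi$, then $\int(\phi-P\phi)\operatorname{MA}(P\phi)=0$ for every such $\phi$.

**(M5)** [Th, §§3.2–3.4] On a smooth curve, a function $f$ that is finite at the points of types 2 and 3 has a Laplacian, defined by $\langle dd^cf,g\rangle=\int f\,dd^cg$. Here $g$ is a piecewise affine test function, and $dd^cg$ is given by sums of outgoing slopes. Subharmonic functions in Thuillier's sense are finite at these points and have positive Laplacian. The measure $dd^c\psi$ of (M1) is the Laplacian of the potentials of $\psi$.

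**Lemma 3.1 (Crofton formula).** *Let $\psi_1,\dots,\psi_{N-1}$ be FS metrics. There are an extension $K/k$ satisfying $(*)$ and an effective one-dimensional $\mathbb Q$-cycle $C$ on $\mathbb P^N_K$ such that*
$$\pi_*(dd^c\chi\wedge[C])=dd^c\chi\wedge dd^c\psi_1\wedge\dots\wedge dd^c\psi_{N-1}$$
*for all FS metrics $\chi$ over $k$. Here $\pi\colon\mathbb P^N_K\to\mathbb P^N_k$ is the projection.*

*Proof.* Let $\psi=\frac1m\log\max_j|s_j|$. Let $K$ be the completed algebraic closure of the rational function field in variables $t_j$ with its Gauss norm. Put $\sigma=\sum_jt_js_j$. For an integral subvariety $V\subset\mathbb P^N_k$ of dimension $d\ge2$, we claim that
$$\pi_*\bigl(T\wedge\tfrac1m[\operatorname{div}\sigma|_{V_K}]\bigr)=T\wedge dd^c\psi\wedge[V]\tag{3.1}$$
for every product $T$ of $d-1$ curvatures of FS metrics over $k$.

Let $g$ be a difference of FS metrics over $k$. Choose a model $\mathcal V$ of $V$ with reduced special fibre, on which all these metrics are determined and the $s_j$ generate a model of $\mathcal O(m)$. The residue field $\tilde k$ is algebraically closed. So the components of $\mathcal V_{\tilde K}$ are the $F_{\tilde K}$, where $F$ runs through the components of $\mathcal V_{\tilde k}$.

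Some $\tilde s_j$ is nonzero on $F$, and the $\tilde t_j$ are linearly independent over $\tilde k$. Thus $\tilde\sigma$ is nonzero on $F_{\tilde K}$. By (M1), the function $\frac1m\log|\sigma|-\psi$ vanishes on the support of $dd^cg\wedge T\wedge[V_K]$. By (M2), the two sides of (3.1) have the same integral against $g$. This proves (3.1).

Extend (3.1) linearly to cycles, and apply it successively to $\psi_1,\dots,\psi_{N-1}$. ∎

**Proposition 3.2 (comparison).** *Let $u$ be classically psh, let $\psi,\chi$ be FS, and let $0<\delta<1$ and $t\in\mathbb R$. Put $f=(1-\delta)u+\delta\chi-\psi$ and $\Omega=\{f>t\}$. Then*
$$\delta^N\operatorname{MA}(\chi)(\Omega)\le\operatorname{MA}(\psi)(\Omega).$$

*Proof.* First pull everything back to the normalization of an integral curve in $\mathbb P^N_K$, where $K$ satisfies $(*)$. We claim that on this curve
$$\delta\,(dd^c\chi)(\Omega)\le(dd^c\psi)(\Omega).\tag{3.2}$$
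If $u\equiv-\infty$ there, then $\Omega$ is empty. Otherwise (M5) gives $dd^cf\ge\delta\,dd^c\chi-dd^c\psi$.

Choose a skeleton whose vertices are of type 2 and include the supports of $dd^c\chi$ and $dd^c\psi$. Let $g$ be $1$ at the vertices in $\Omega$ and $0$ at the others. Extend $g$ affinely on edges, and then to the curve by retraction. Then
$$\delta(dd^c\chi)(\Omega)-(dd^c\psi)(\Omega)\le\int f\,dd^cg=-\sum_{\text{edges }[v,w]}\frac{(f(v)-f(w))(g(v)-g(w))}{\operatorname{length}[v,w]}\le0 .$$
The last inequality holds because $g(v)>g(w)$ implies $f(v)>t\ge f(w)$. This proves (3.2).

By Lemma 3.1 and the projection formula, (3.2) gives
$$\delta\,\bigl((dd^c\chi)^{j+1}\wedge(dd^c\psi)^{N-j-1}\bigr)(\Omega)\le\bigl((dd^c\chi)^j\wedge(dd^c\psi)^{N-j}\bigr)(\Omega)$$
for $0\le j<N$. Combine these $N$ inequalities. ∎

View metrics as logarithmically homogeneous functions on $\mathbb A^{N+1}\setminus\{0\}$. Let $r=|c|<1$ with $c\in k^\times$. Call a metric $\phi$ *$r$-constant* if $\phi(a)=\phi(b)$ for every extension $K$ satisfying $(*)$ and all $a,b\in K^{N+1}$ with $|a|=1$ and $|a-b|\le r$. Here $|\cdot|$ is the maximum norm.

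Every FS metric $\psi=\frac1m\log\max_j|s_j|$ is $r$-constant for small $r$. Indeed, on $\{|a|=1\}$ the $s_j$ are Lipschitz and $\max_j|s_j|$ is bounded away from zero, uniformly in $K$.

For arbitrary $r$, let $T$ be a square matrix of indeterminates and expand
$$s_j((1+cT)z)=\sum_\alpha s_{j\alpha}(z)T^\alpha .$$
The FS metric $\psi^{(r)}=\frac1m\log\max_{j,\alpha}|s_{j\alpha}|$ satisfies
$$\psi^{(r)}(a)=\sup_{|b-a|\le r}\psi(b)\qquad(|a|=1).$$
Thus $\psi^{(r)}$ is the least $r$-constant metric above $\psi$.

**Proposition 3.3 (uniform estimate).** *Let $\psi$ be an $r$-constant FS metric and let $u$ be classically psh. Suppose that $|\psi-\phi_0|+\log(1/r)\le B$ and $u-\psi\le B$. Then*
$$\bigl(\sup\,(u-\psi)^+\bigr)^{N+1}\le4(8B)^N\int(u-\psi)^+\operatorname{MA}(\psi).$$

*Proof.* Let $x$ be a point with $\tau=(u-\psi)(x)>0$. The hypotheses and the integral are unchanged by field extension. So we may assume that $x$ is rational, say $x=[1:a_1:\dots:a_N]$ with $|a_i|\le1$.

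Let $\xi$ be the Shilov point of the polydisc $\{|z_i/z_0-a_i|\le r\}$. The potential $\psi-\log|z_0|$ is constant on this polydisc. By (G2), $(u-\psi)(\xi)\ge\tau$.

Put $\chi=\log\max\{|cz_0|,\ |z_i-a_iz_0|\ (1\le i\le N)\}$. A linear change of coordinates shows that $\operatorname{MA}(\chi)$ is the Dirac mass at $\xi$. Also $\phi_0+\log r\le\chi\le\phi_0$, so $|\chi-\psi|\le B$.

Apply Proposition 3.2 with $\delta=\tau/(8B)$ and $t=\tau/2$. Since $f(\xi)\ge\tau-2\delta B>\tau/2$, we have $\xi\in\Omega$. Hence $\operatorname{MA}(\psi)(\Omega)\ge\delta^N$. On $\Omega$ we have $u-\psi>\tau/4$. The integral is therefore at least $\frac\tau4(\tau/8B)^N$. ∎

**Corollary 3.4.** *For fixed $r$, a uniformly bounded monotone net of $r$-constant FS metrics converges uniformly.*

*Proof.* By (M3), the energies form a bounded monotone net. For members $\psi\le\psi'$, Proposition 3.3 and (M3) give
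$$\sup(\psi'-\psi)^{N+1}\le4(8B)^N(N+1)\bigl(E(\psi')-E(\psi)\bigr),$$
with $B$ independent of $\psi$ and $\psi'$. ∎

**Theorem 3.5.** *On $\mathbb P^N$, the envelope of every continuous metric is continuous, and every classically psh metric is approximable.*

*Proof.* Continuous metrics that are $r$-constant for some $r$ are dense, and $P$ is $1$-Lipschitz for the supremum norm. So for both assertions it suffices to consider an $r$-constant continuous metric $\phi$.

If $\psi\le\phi$ is FS, then $\psi\le\psi^{(r)}\le\phi$. Hence $P\phi$ is the supremum of an increasing net of $r$-constant FS metrics. By Corollary 3.4, it is the uniform limit of a sequence $\psi_n\le\phi$ of such metrics. This proves the first assertion, so (M4) applies.

If $u\le\phi$ is classically psh, then
$$\int(u-\psi_n)^+\operatorname{MA}(\psi_n)\le\int(\phi-\psi_n)\operatorname{MA}(\psi_n)\longrightarrow\int(\phi-P\phi)\operatorname{MA}(P\phi)=0 .$$
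Proposition 3.3 gives $u\le P\phi$. ∎

## 4. Closed polydiscs

**Proposition 4.1.** *Over any $k$, every classically psh function $u$ on the closed unit polydisc $\mathbb B^N$ is approximable.*

*Proof.* We use induction on $N$, for all fields at once. The case $N=0$ is trivial. By Lemma 2.1 we may assume $(*)$. Let $\phi>u$ be continuous.

Let $\eta$ be the Gauss point of $\mathbb B^1$, and put $F_i=z_i^{-1}(\eta)\cong\mathbb B^{N-1}_{\mathscr H(\eta)}$. By (G1), $u|_{F_i}$ is classically psh. By induction, there is an FS function $\psi_i$ on $F_i$ with $u<\psi_i<\phi$ there.

The ring $k(z_i)[z_j:j\ne i]$ is dense in $\mathcal O(F_i)$, and denominators have constant absolute value on $F_i$. So we may write $\psi_i$ using polynomials over $k$. This extends $\psi_i$ to $\mathbb A^N$, where it may take the value $-\infty$.

The compact set $\{x\in\mathbb B^N:\psi_i(x)\ge\phi(x)\}$ misses $F_i$. Its image under $z_i$ therefore lies in finitely many residue discs $\{|z_i-a_l|<1\}$. Put $q=\prod_l(z_i-a_l)$. Then $|q|<1$ on this compact set, $|q|=1$ on $F_i$, and $|q|\le1$ on $\mathbb B^N$. After adding a large integer multiple of $\log|q|$ to $\psi_i$, we have $\psi_i<\phi$ on all of $\mathbb B^N$.

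Apply (2.1) to $\max_i\psi_i$, with $c$ and $-c'$ large. We get $\psi_0$ with $\psi_0<\phi$ on $\mathbb B^N$ and $\psi_0>u$ on $\bigcup_iF_i$. Define
$$v=\max\{u,\psi_0\}\ \text{ on }\mathbb B^N,\qquad v=\psi_0\ \text{ on }\mathbb A^N\setminus\mathbb B^N .$$
The compact set $\{u\ge\psi_0\}$ lies in $\mathbb B^N\setminus\bigcup_iF_i$, which is open in $\mathbb A^N$. Hence $v/D$ is the potential of a classically psh metric on $\mathbb P^N$.

Extend $\phi-\psi_0$ from $\mathbb B^N$ to a positive continuous function $\theta$ on $\mathbb P^N$. Theorem 3.5 gives an FS metric strictly between $v/D$ and $(\psi_0+\theta)/D$. On $\mathbb B^N$, its potential multiplied by $D$ is an FS function strictly between $u$ and $\phi$. ∎

## 5. Arbitrary affinoids

We now prove the first assertion of Theorem A. By Lemma 2.1, we may assume that $(*)$ holds and that $X$ is a closed subspace of $Y=\mathbb B^N$.

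### 5.1. A weighted Rossi principle

**Lemma 5.1.** *Let $W\subset X$ be a strictly affinoid domain with topological boundary $\partial_XW$. Let $\phi$ be continuous on $X$ and let $w$ be approximable on $W$. If $w\le\phi$ on $W$ and $w\le P\phi$ on $\partial_XW$, then $w\le P\phi$ on $W$.*

*Proof.* Subtracting an arbitrarily small constant from $w$, we may assume that both hypotheses are strict inequalities. Dini's lemma gives a pure FS function $\chi=\frac1m\log|f|$ on $X$, where $|f|=\max_i|f_i|$, such that $\chi<\phi$ on $X$ and $w<\chi$ on $\partial_XW$.

The function on $W$ equal to $\chi$ on $\partial_XW$ and to $\phi$ elsewhere is lsc. So there is a pure FS function $\psi\ge w$ on $W$ with $\psi<\phi$ on $W$ and $\psi<\chi$ on $\partial_XW$. We may use the same $m$ for $\chi$ and $\psi$. It suffices to show that each term $\frac1m\log|g|$ of $\psi$ is at most $P\phi$.

The compact set $\{|g|\ge|f|\}$ lies in the topological interior of $W$. We can therefore complete $W_0=W$ to a finite cover of $X$ by strictly affinoid domains $W_j$ such that $|g|<|f|$ on $W_0\cap W_j$ for $j\ge1$.

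Consider the affinoid
$$X^+=\{(x,t)\in X\times\mathbb A^1:\ |tf_i|\le1\text{ for all }i\},$$
covered by the preimages $W_j^+$ of the $W_j$. The function $tg$ is topologically nilpotent on $W_0^+\cap W_j^+$ for $j\ge1$. So the Čech $0$-cochains $c_n=((tg)^n,0,\dots,0)$ have coboundaries tending to zero.

By Tate acyclicity and the open mapping theorem, there are $H_n\in\mathcal O(X^+)$ with $c_n-H_n\to0$. By density, we may take $H_n\in\mathcal O(X)[t]$. Fix $n$ with $|c_n-H_n|\le1$ everywhere, and let $h\in\mathcal O(X)$ be the coefficient of $t^n$ in $H_n$.

The fibre of $X^+$ over $x$ is the disc of radius $1/|f(x)|$. Cauchy's estimate gives
$$|h-g^n|\le|f|^n\ \text{ on }W,\qquad |h|\le|f|^n\ \text{ on }X\setminus W .$$
Thus the FS function $\max\{\frac1{mn}\log|h|,\chi\}$ equals $\max\{\frac1m\log|g|,\chi\}$ on $W$ and equals $\chi$ elsewhere. It is at most $\phi$, hence at most $P\phi$. ∎

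### 5.2. A multivalued retraction

**Lemma 5.2.** *There are a finite surjective morphism $b\colon\tilde Y\to Y$ and morphisms $a_1,\dots,a_d\colon\tilde Y\to X$ with the following properties. For every extension $K$ satisfying $(*)$ and every $\tilde y\in\tilde Y(K)$:*

1. *the family $(a_i(\tilde y))_i$ depends, up to order, only on $b(\tilde y)$;*
2. *if $b(\tilde y)\in X(K)$, then $b(\tilde y)$ belongs to this family.*

*Proof.* Let $X_j$ be a reduced irreducible component of $X$. Noether normalization [BGR, 6.1.2/1] gives a morphism $Y\to\mathbb B^{n_j}$ whose restriction to $X_j$ is finite and surjective.

Take a normal closure of the corresponding extension of fraction fields, with automorphism group $G_j$. The conjugates of $\mathcal O(X_j)$ generate a finite $\mathcal O(\mathbb B^{n_j})$-algebra. Its spectrum $\tilde X_j$ carries an action of $G_j$ and a finite surjective map to $X_j$.

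The ring of invariants is radicial over the normal ring $\mathcal O(\mathbb B^{n_j})$. Two homomorphisms to a field that agree on the invariants of a finite group are conjugate [Bo, V.2.2]. Hence $G_j$ is transitive on the fibres of $\tilde X_j(K)\to\mathbb B^{n_j}(K)$.

Let $\tilde Y$ be the fibre product over $Y$ of the spaces $Y\times_{\mathbb B^{n_j}}\tilde X_j$. Take for the $a_i$ all the maps
$$\tilde Y\to\tilde X_j\xrightarrow{\,g\,}\tilde X_j\to X,\qquad g\in G_j .$$
Both properties follow from transitivity and the surjectivity of $\tilde X_j(K)\to X_j(K)$. ∎

Define continuous functions on $\tilde Y$ by $\Delta_i=\max_l|z_l\circ a_i-z_l\circ b|$. Two points of $\tilde Y$ over the same point of $Y$ lift to $K$-points over a common $K$-point, for a suitable $K$. So the unordered family of pairs $(\Delta_i(\tilde y),a_i(\tilde y))$ depends only on $b(\tilde y)$.

In particular, the ordered values $\Delta_{(1)}\le\dots\le\Delta_{(d)}$ descend to continuous functions on $Y$. Put $\Delta_{(d+1)}=\infty$ and
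$$Z_e=\{\Delta_{(e)}=0\},\qquad U_e=\{\Delta_{(e)}<\Delta_{(e+1)}\}.$$
Each $Z_e$ is Zariski closed, being the image under $b$ of a Zariski closed set. As sets,
$$X=Z_1\supset Z_2\supset\dots\supset Z_{d+1}=\emptyset .$$
The open set $U_e\subset Y$ contains $Z_e\setminus Z_{e+1}$.

On $b^{-1}(U_e)$, the set $I(\tilde y)$ of indices of the $e$ smallest $\Delta_i$ is locally constant. For $v$ classically psh on $X$, define
$$(A_ev)(b(\tilde y))=\frac1e\sum_{i\in I(\tilde y)}v(a_i(\tilde y)).$$
By (G1), including finite descent, **$A_ev$ is classically psh on $U_e$. It equals $v$ on $Z_e\setminus Z_{e+1}$.**

### 5.3. Proof of approximability

Let $u$ be classically psh on $X$ and let $\phi\ge u$ be continuous. Suppose that $\{u>P\phi\}$ is nonempty. Let $e$ be maximal such that this set lies in $Z_e$.

Choose $x_0\notin Z_{e+1}$ with $u(x_0)>P\phi(x_0)$. Choose $s\in\mathcal O(Y)$ that vanishes on $Z_{e+1}$, with $|s|\le1$ and $s(x_0)\ne0$. For small $\varepsilon>0$, the classically psh function $v=u+\varepsilon\log|s|$ satisfies
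$$v\le\phi,\qquad v\le P\phi\ \text{ on }X\setminus Z_e,\qquad M:=\max_X(v-P\phi)>0 .$$

Choose $c\in k^\times$ so small that $v\le P\phi$ wherever $|s|\le|c|$. Then $M$ is attained on the compact set
$$Z'=Z_e\cap\{|s|\ge|c|\}\subset U_e .$$
Let $g_1,\dots,g_l\in\mathcal O(Y)$ define $Z_e$, and write $|g|=\max_i|g_i|$. For $\rho\in|k^\times|$, put
$$W_\rho=\{x\in X:\ |s|\ge|c|,\ |g|\le\rho\}.$$
These affinoid domains decrease to $Z'$ as $\rho\to0$. Put $w=A_ev$.

*Step 1: $w$ is approximable on $W_\rho$ for small $\rho$.* On $Y\times\mathbb B^1$, with last coordinate $t$, put $\gamma=\max\{|g|,|ts-c|\}$. The zero set of $\gamma$ projects into $Z'$. So for some $\rho_0>0$, the compact set $\{\gamma\le\rho_0\}$ projects into $U_e$.

Let $\rho<\rho_0$ and let $C$ be large. By Lemma 2.2, the pullback of $\max\{w,-C\}$ to $\{\gamma\le\rho\}$ extends to a classically psh function on $Y\times\mathbb B^1$. This extension is approximable by Proposition 4.1. Pull it back to $W_\rho$ along $x\mapsto(x,c/s)$, and let $C\to\infty$.

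*Step 2: an estimate off $Z_e$.* Choose $\eta>0$ so small that
$$M':=\max\Bigl\{\eta,\ \frac{e-1}{e}(M+\eta)\Bigr\}<M .$$
On $b^{-1}(X\cap U_e)$, the function
$$\tilde y\longmapsto\max_{i\in I(\tilde y)}\bigl(v(a_i(\tilde y))-P\phi(b(\tilde y))\bigr)$$
is usc, and it is at most $M$ over $Z'$. For small $\rho$ it is therefore less than $M+\eta$ over $W_\rho$. In the same way, $w<\phi+\eta$ on $W_\rho$ for small $\rho$.

Let $x\in W_\rho\setminus Z_e$ and let $\tilde y$ lie over $x$. By Lemma 5.2(2), some $i\in I(\tilde y)$ has $\Delta_i(\tilde y)=0$, so $a_i(\tilde y)=x$. This index contributes $v(x)-P\phi(x)\le0$ to the average $w(x)-P\phi(x)$. Hence
$$w(x)-P\phi(x)\le\frac{e-1}{e}(M+\eta)\le M' .$$

*Step 3: conclusion.* At a point of $\partial_XW_\rho$ we have $|g|=\rho$ or $|s|=|c|$. If the point lies in $Z_e$, then $|s|=|c|$, and so $w=v\le P\phi$ there. Otherwise Step 2 applies.

Thus $w-M'\le P\phi$ on $\partial_XW_\rho$, and $w-M'\le\phi$ on $W_\rho$. Lemma 5.1 gives $w-M'\le P\phi$ on $W_\rho$. Since $w=v$ on $Z'$, we get $M\le M'$, a contradiction.

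Therefore $u\le P\phi$. This proves the first assertion of Theorem A and its corollary. ∎

## 6. Sequences, and the proof of Theorem B

**Lemma 6.1.** *Assume $(*)$. Let $U\subset\mathbb A^N$ be open and let $x\in U$. There are a compact set $S\subset U$, an open set $O\subset\mathbb A^{N+n}$ projecting into $S$, and an analytic section of $\operatorname{pr}\colon O\to U$ near $x$, with the following property.*

*For every $C>0$ there is $D>0$ such that, whenever $w$ is classically psh on $U$ and $w\le C$ on $S$, the function $D^{-1}\max\{w\circ\operatorname{pr},-C\}$ on $O$ is the potential of a classically psh metric on $\mathcal O_{\mathbb P^{N+n}}(1)$. These metrics are bounded uniformly in $w$.*

*Proof.* Choose a compact neighbourhood $S=\{|f_i|\le1,\ |h_j|\ge1\}\subset U$ of $x$, with polynomials $f_i$ and $h_1,\dots,h_n$, such that all the inequalities are strict at $x$. Fix $c\in k$ with $0<|c|<1$. On $\mathbb A^{N+n}$, with new coordinates $t_j$, put
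$$\gamma=\max_{i,j}\{|f_i|,\ |t_j|,\ |(t_jh_j-1)/c|\}.$$
The set $\{\gamma\le1\}$ is compact and projects into $S$. For some $\rho<1$, the section $t_j=1/h_j$ maps $x$ into $O=\{\gamma<\rho\}$.

Apply Lemma 2.2 with $\rho_0=1$. Then take the maximum with the function $\psi_0$ obtained from $A\log(\gamma/\rho_1)$ by (2.1), with constants chosen so that $\psi_0\ge-C$ everywhere and $\psi_0=-C$ on $O$. The result lies between $\psi_0$ and $\psi_0+2C$, and equals $\psi_0$ outside a compact set. ∎

### End of the proof of Theorem A

Call a function on a compact space *countably determined* if it is the infimum of countably many continuous functions. Dini's lemma gives two facts.

- If a decreasing net of continuous functions has a countably determined limit, some decreasing sequence of its members has the same limit.
- Suppose that a compact space is covered by the continuous images of countably many compact spaces. If a usc function pulls back to a countably determined function on each, then it is countably determined.

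For the second fact, apply Dini's lemma on each covering space to the net of continuous majorants of the function.

Let $T\subset\operatorname{Int}(X)$ be compact. We must show that $u|_T$ is countably determined. Preimages of interior points under field extension are interior [GR, §2.12]. So by the second fact we may work in the setting of §5.

First let $v$ be a bounded classically psh metric on a projective space. It is the limit of a bounded decreasing net of pure FS metrics $\psi$. By Corollary 3.4, the net $\psi^{(r)}$ converges uniformly to a continuous metric $v_r\ge v$. Each $\psi$ equals $\psi^{(r)}$ for small $r$. Hence $v=\inf_nv_{r_n}$ for any sequence $r_n\to0$ in $|k^\times|\cap(0,1)$.

Now apply Lemma 6.1 and let $C\to\infty$ through the integers. It follows that a classically psh function on an open subset of $\mathbb A^N$ is countably determined on compact subsets.

Finally, $\operatorname{Int}(X)\subset\operatorname{Int}(Y)$, and $\operatorname{Int}(Y)$ is open in $\mathbb A^N$. The set $T$ is the union of the countably many compact sets $T\cap Z_e\cap\{\Delta_{(e+1)}\ge1/n\}$. On each of them, $u$ is the restriction of the classically psh function $A_eu$ on $U_e\cap\operatorname{Int}(Y)$. ∎

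### Proof of Theorem B

The implications (3)⇒(1)⇒(2) are clear.

**(2)⇒(1).** The map $p$ is closed and surjective on analytifications, so $u$ is usc. The remaining assertion is local. So it suffices to consider a morphism from a connected rig-smooth strictly affinoid curve $C=\mathcal M(\mathcal B)$ to an affine open subset of $X_K$.

Take the closure of a closed point of the generic fibre of $Y_K\times_{X_K}\operatorname{Spec}\mathcal B$. It is finite and surjective over the Dedekind scheme $\operatorname{Spec}\mathcal B$. Thus a finite cover of $C$ lifts to $Y_K$, and finite descent (G1) applies.

**(1)⇒(3).** Replacing $L$ by a multiple, assume that $X\subset\mathbb P^N$ and $L=\mathcal O(1)$. View metrics as logarithmically homogeneous functions on the affine cone $V$ over $X$, with value $-\infty$ at the vertex.

Let $\phi\ge u$ be continuous. The set $S=\{\phi\le0\}\subset V$ is compact. The function $\max\{u,0\}$ is classically psh on $V$, since it vanishes near the vertex. It also vanishes on $S$.

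Suppose that $u>P\phi$ somewhere. Then there is $x\in V$ with $P\phi(x)=0<u(x)$. Apply the corollary of Theorem A to the intersection of $V$ with a large polydisc. By density, we get a polynomial $f$ with $|f(x)|>\max_S|f|$.

Write $f=\sum_jf_j$ in homogeneous parts. For $y\in S$, the disc $\{ty:|t|\le1\}$ maps into $S$. So Cauchy's estimate gives $\max_S|f_j|\le\max_S|f|$. Hence there are $j\ge1$ and $a\in\mathbb R$ with
$$\max_S|f_j|<e^a<|f_j(x)| .$$
By homogeneity, $\frac1j(\log|f_j|-a)\le\phi$. Its maximum with any FS metric below $\phi$ is an FS metric below $\phi$ that is positive at $x$. This contradicts $P\phi(x)=0$, so $u$ is approximable.

The compact set $V\cap\{\max_i|z_i|=1\}$ maps onto $X$, and it lies in the interior of an affinoid domain of $V$. By Theorem A and the two facts above, $u-\log\max_i|z_i|$ is countably determined on $X$, and a sequence suffices. ∎

## 7. Continuity of envelopes

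Write $v^*$ for the usc regularization of $v$.

**Lemma 7.1.** *Assume $(*)$. Let $v$ be the supremum of a nonempty, locally uniformly bounded above family of classically psh functions on an analytic open subset of a smooth variety $Y$. Then $v^*$ is classically psh.*

*Proof.* First consider instead a bounded above family of classically psh metrics on a projective space, with supremum $v$. By Theorem 3.5, $v^*\le P\phi\le\phi$ for every continuous $\phi\ge v$. Thus $v^*$ is the decreasing limit of the metrics $P\phi$. These are uniform limits of FS metrics, so $v^*$ is classically psh.

If $q$ is a continuous map with a continuous section $\iota$, then
$$(v\circ q)^*\circ\iota=v^* .\tag{7.1}$$
Indeed, the left side is usc and at least $v$, while $(v\circ q)^*\le v^*\circ q$.

Now let $Y=\mathbb A^N$. The projective case, Lemma 6.1 and (7.1) show that, for all large $C$, the function $\max\{v^*,-C\}$ is classically psh near a given point. The neighbourhood does not depend on $C$. Let $C\to\infty$.

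In general, a point $x\in Y$ has a Zariski neighbourhood $V$ that is open in a hypersurface $\{F(z,w)=0\}\subset\mathbb A^{n}\times\mathbb A^1$, with $\partial F/\partial w$ invertible on $V$. The map
$$V\times\mathbb A^1\to\mathbb A^{n+1},\qquad(z,w,t)\mapsto(z,w+t),$$
is étale. It induces an isomorphism of completed residue fields at $(x,0)$, so it is a local analytic isomorphism there [Be93, Theorem 3.4.1]. Apply the case of affine space near $(x,0)$, and use (7.1) for the projection to $V$. ∎

### Proof of Theorem C

Assume $(*)$ first. Put $v=P\phi$. By [dJ], there is an alteration $p\colon Y\to X$ with $Y$ smooth and projective; if $X$ has several components, take a disjoint union. Let
$$Y\xrightarrow{\,p'\,}T\xrightarrow{\,q\,}X$$
be the Stein factorization. By Lemma 7.1, $w=(p^*v)^*$ is classically psh.

The fibres of $p'$ are connected and proper. In a frame pulled back from $X$, the potential of $w$ is constant on each fibre by (G2). So $w$ descends to a metric on $T$, which is usc because $p'$ is closed and surjective. By minimality of usc regularizations, this metric is $(q^*v)^*$.

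The map $q$ is open. Indeed, it factors through the normalization of $X$. A finite surjective map from an integral variety to a normal one is open on analytifications [Be90, Lemma 3.2.4]. The normalization map is a universal homeomorphism, so it induces a homeomorphism of analytifications.

Hence $(q^*v)^*=q^*(v^*)$, and so $p^*(v^*)=w$. By Theorem B, $v^*$ is approximable. Since $v^*\le\phi$, we get $v^*\le P\phi=v$. Thus $v$ is both usc and lsc.

For general $k$, take $K$ as in Lemma 2.1. The scheme $X_K$ is geometrically unibranch [EGA, §6.15]. So $P(\pi^*\phi)$ is continuous. For $\varepsilon>0$, Dini's lemma gives an FS metric $\psi\le\pi^*\phi$ with
$$\psi\ge P(\pi^*\phi)-\varepsilon\ge\pi^*P\phi-\varepsilon .$$
Then $\pi_*\psi$ is FS and at most $\phi$, so $P\phi-\varepsilon\le\pi_*\psi\le P\phi$. Hence $P\phi$ is continuous. ∎

## 8. Pluriharmonic functions

In this section $k$ is nontrivially valued and all affinoids are strict. We use four known results.

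- Pluriharmonic functions are $\mathbb R$-PL on curves, and on affinoids with a strictly semistable model [GR, Propositions 3.15, 7.8].
- Under $(*)$, a rig-smooth affinoid has a quasi-étale covering by a compact space with a strictly semistable model [Te, Theorem 3.4.1].
- G-locally on its target, a quasi-étale morphism of affinoids is the embedding of an affinoid domain followed by a finite étale morphism [Hu, Lemma 2.2.8].
- The image of a flat morphism of affinoids is a finite union of affinoid domains [BL, Corollary 5.11].

**Lemma 8.1.** *Let $q\colon Y\to X$ be a finite flat morphism of affinoids, let $V\subset Y$ be an affinoid domain, and let $h\colon X\to\mathbb R$. If $h\circ q$ is $\mathbb R$-PL on $V$, then $h$ is $\mathbb R$-PL on $q(V)$.*

*Proof.* After subdividing $V$, we may assume that $V$ is a rational domain and that $h\circ q=\sum_j\lambda_j\log|f_j|$ with units $f_j$. Approximating the $f_j$ by fractions, we may take $f_j\in\mathcal O(Y)$, invertible on $V$.

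Each such $f$ satisfies a monic equation $\sum_ia_if^i=0$ over $\mathcal O(X)$. At each point of $V$, the maximum of the $|a_if^i|$ is positive and is attained at two indices $i<i'$. On the rational domain where this happens,
$$\log|f|=\frac1{i'-i}\log|a_i/a_{i'}| .$$
So $V$ has a finite affinoid cover on whose members $h\circ q$ is a linear combination of functions $\log|a\circ q|$, with $a\in\mathcal O(X)$ nonvanishing there. The same formulas hold for $h$ on the images of these members, which are finite unions of affinoid domains. ∎

**Lemma 8.2.** *Let $h$ be pluriharmonic on an affinoid $X$. If $h$ vanishes on a Zariski closed set $Z$, then $h$ vanishes on a neighbourhood of $Z$.*

*Proof.* It suffices to treat $Z=V(g)$. Indeed, suppose that $Z=V(g_1,\dots,g_l)$. The case of one equation shows that $h=0$ on $V(g_1,\dots,g_{l-1})\cap\{|g_l|\le\rho\}$ for some $\rho\in|k^\times|$. We replace $X$ by $\{|g_l|\le\rho\}$ and induct on $l$.

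Treating components separately, assume that $X\subset\mathbb B^N$ is integral of dimension $n$ and that $\emptyset\ne Z\ne X$. Choose $p\colon\mathbb B^N\to\mathbb B^{n-1}$ finite on $Z$. For $c\in k^\times$, put $X_c=\{|g|\le|c|\}$.

We claim that $(p,g/c)\colon X_c\to\mathbb B^n$ is finite for small $|c|$. By [BGR, 6.3.4/1], each coordinate $z_i$ satisfies a relation $F_i(p,z_i)=gb_i$ on $X$. Here $F_i$ is monic in $z_i$ with power-bounded coefficients, and $b_i\in k\langle z\rangle$. Thus $\mathcal O(X_c)$ is a quotient of
$$k\langle p,t,z\rangle/\bigl(F_i(p,z_i)-ct\,b_i(z)\bigr)_i .$$
If all $\|cb_i\|<1$, this algebra is finite over $k\langle p,t\rangle$ by the topological Nakayama lemma. This proves the claim.

Since $X_c$ has pure dimension $n$, its Shilov points lie over the Gauss point of $\mathbb B^n$. In particular they lie in $p^{-1}(\eta)$, where $\eta$ is the Gauss point of $\mathbb B^{n-1}$.

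Fix a small $c_0$. The fibre $C=X_{c_0}\cap p^{-1}(\eta)$ is an $\mathscr H(\eta)$-affinoid of dimension at most one, so $h|_C$ is $\mathbb R$-PL. An $\mathbb R$-PL function is constant near every rigid point. The set $C\cap Z$ consists of finitely many rigid points of $C$, at which $h=0$.

By compactness, $h=0$ on $C\cap X_c$ for small $|c|$. This set contains the Shilov boundary of $X_c$. Applying (G2) to $\pm h$ gives $h=0$ on $X_c$. ∎

### Proof of Theorem D

We may assume that $X$ is affinoid. Over the completed algebraic closure, finitely many rational domains and absolute values of units are defined over a finite extension of $k$. By Lemma 8.1, we may therefore assume $(*)$. We may also assume that $X$ is reduced.

Suppose first that $X$ is rig-smooth. Then $X$ is covered by the images of finitely many quasi-étale morphisms from affinoids with strictly semistable models. The pullbacks of $h$ to these affinoids are $\mathbb R$-PL. The local factorization from [Hu] and Lemma 8.1 show that $h$ is $\mathbb R$-PL.

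In general we induct on $\dim X$. The singular locus $Z=V(g_1,\dots,g_l)$ has smaller dimension, so $h|_Z$ is $\mathbb R$-PL. By [BGR, 8.2.2/2], there are functions $f_\alpha$ on $Z$ without common zero such that $h$ is a linear combination of logarithms of absolute values of units on each domain $\{|f_\alpha|=\max_\beta|f_\beta|\}$.

Lift the $f_\alpha$ to $X$. For small $\rho\in|k^\times|$, they define a rational cover $(V_\alpha)$ of the tube $\{\max_i|g_i|\le\rho\}$. Lift the units to the $V_\alpha$. They remain units after shrinking $\rho$.

On each $V_\alpha$ we obtain a pluriharmonic $\mathbb R$-PL function $h_\alpha$ equal to $h$ on $V_\alpha\cap Z$. By Lemma 8.2, $h=h_\alpha$ on $V_\alpha$ after shrinking $\rho$ again. So $h$ is $\mathbb R$-PL on the tube. The rest of $X$ is covered by the rig-smooth affinoids $\{|g_i|\ge\rho\}$. ∎
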